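\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,parskip,geometry}
\usepackage[hidelinks]{hyperref}
\subjclass[2020]{Primary 11N37; Secondary 11H06, 11E76, 11N36}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\A{\mathcal{A}}
\newcommand\B{\mathcal{B}}
\newcommand\I{\mathcal{I}}
\newcommand\LL{\mathcal{L}}
\newcommand\X{\mathcal{X}}
\newcommand\Y{\mathcal{Y}}
\newcommand\SL{\mathrm{SL}}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\area}{area}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Root lattices and the divisor problem]{Root lattices of binary forms and the quartic divisor problem}
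\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $F$ be an irreducible integral binary form of degree at least $3$. Each root of $F$ modulo $n$ determines a sublattice of $\Z^2$ of index $n$. We show that the shapes of these lattices equidistribute as $n$ varies. As a consequence, when $(u,v)$ runs over a square of side $X$, the divisors of $F(u,v)$ can be counted with an error of $o(X^2)$ up to and slightly beyond the level $X^2$. For quartic $F$ this gives the second main term in the divisor problem, where Daniel's theorem has an error of $O(X^2\log\log X)$.
\end{abstract}
\maketitle

\section{Introduction}
Given an irreducible polynomial with integer coefficients, one expects its roots $\nu$ modulo $n$ to behave like random residues. Hooley \cite{hooley} showed that in degree at least $2$, the fractions $\nu/n$ are uniformly distributed modulo $1$ as $n$ varies. Kowalski and Soundararajan \cite{KS} later traced this to a general property of sets built by the Chinese remainder theorem.

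For many applications, what matters is the lattice of solutions to $u\equiv \nu v\pmod{n}$. Its shape changes completely when $\nu/n$ moves by a few multiples of $1/n$, so Hooley's theorem says nothing about it. The shapes need not be random, either. If $\nu^2+1\equiv 0\pmod n$, the lattice is an ideal of $\Z[i]$ and is therefore always square. For real quadratics the lattices lie on finitely many closed geodesics, a fact exploited by Marklof and Welsh \cite{MW}. The set of \emph{all} sublattices of index $n$ does equidistribute, and this controls the small solutions of a random linear congruence \cite{COU,SV}. But there are at least $n$ such sublattices, and on average only $O(1)$ of them come from roots. We will show that in every degree beyond $2$, these few still equidistribute.

Fix a form $F\in\Z[u,v]$ of degree $d\ge 3$ that is irreducible over $\Q$. A \textsf{root lattice} is a lattice
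\[ L=\Z\mathbf v+n\Z^2,\qquad\text{where $\mathbf v\in\Z^2$ is primitive and $n\mid F(\mathbf v)$}. \]
Its index is $n_L=n$. The root lattices of index $n$ correspond to the zeros of $F$ in $\PP^1(\Z/n\Z)$. If $p^e\parallel n$, we call $L+p^e\Z^2$ the \textsf{component} of $L$ at $p$.

Let $\X=\SL_2(\R)/\SL_2(\Z)$ be the space of plane lattices of covolume $1$, with invariant probability measure $\mu_{\X}$. The \textsf{shape} $[L]\in\X$ of a lattice $L$ is its dilate of covolume $1$. For $f\colon\X\to\R$, let $\|f\|$ be the least $C$ such that
\[ |f(\Lambda)|\le C\quad\text{and}\quad |f(h\Lambda)-f(\Lambda)|\le C\|h-I\|\qquad(\Lambda\in\X,\ h\in\SL_2(\R)). \]

\begin{thm}\label{thm:shapes}
The shapes of the root lattices, ordered by index, are equidistributed in $\X$. More precisely, for $x\ge3$,
\[ \sum_{n_L\le x} w(L)\left(f([L])-\int_\X f\,d\mu_\X\right)\ll \|f\|\,\frac{x}{(\log x)^{1/30}}. \]
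Here $w$ is any weight with $|w(L)|\le 1$ that depends only on the components of $L$ at the primes $p\le\log x$.
\end{thm}

The number of terms in the sum is asymptotic to a positive multiple of $x$. So if $\nu$ runs over the roots mod $n$ of a monic irreducible polynomial of degree at least $3$, the points $(\nu+i)/n$ equidistribute on the modular surface.

Root lattices are the standard tool for counting divisors of the values of $F$. Let $\alpha(n)$ be the proportion of $\mathbf v\in(\Z/n\Z)^2$ with $F(\mathbf v)=0$. In a region of diameter $X$, one expects the same proportion of the integer points to satisfy $n\mid F(\mathbf v)$. Greaves \cite{greaves} and Daniel \cite{daniel} developed a lattice point method that confirms this on average for $n\le X^2/(\log X)^{C}$. The method must stop short of $X^2$, since a lattice of that index meets the region in about one point, and the count then depends on its shape. Theorem \ref{thm:shapes} carries us across this threshold.

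Call a subset of $\R^2$ \textsf{admissible} if it is defined by a bounded number of polynomial inequalities of bounded degree.

\begin{thm}\label{thm:level}
There is a constant $c=c(d)>0$ such that
\[ \sum_{n\le y}\Big(\#\{\mathbf v\in\B\cap\Z^2:\mathbf v\ne0,\ n\mid F(\mathbf v)\}-\alpha(n)\area(\B)\Big)\ll\frac{X^2}{(\log X)^c}, \]
uniformly for $X\ge 3$, admissible $\B\subset[-X,X]^2$, and $y\le X^2(\log X)^c$.
\end{thm}

The level $X^2$ is exactly what is needed to sum the divisor function $\tau$ over the values of a quartic form. For cubic forms, Greaves \cite{greaves} found main terms of orders $X^2\log X$ and $X^2$. For irreducible quartic forms, Daniel \cite{daniel} found the leading term, with an error of $O(X^2\log\log X)$. (He sums over the region $|F|\le X^4$.) To our knowledge, the existence of a second main term has remained open in this case.

\begin{thm}\label{thm:quartic}
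Suppose that $d=4$, and fix a bounded admissible set $\B_0$. There are constants $C_1,C_2$, and $c'>0$ such that
\[ \sum_{\substack{\mathbf v\in X\B_0\cap\Z^2\\ \mathbf v\neq 0}}\tau(|F(\mathbf v)|)=C_1X^2\log X+C_2X^2+O\left(\frac{X^2}{(\log X)^{c'}}\right). \]
\end{thm}

The constants $C_1$ and $C_2$ are given in \eqref{eq:constants}. Our method saves only a power of the logarithm. It also depends on averaging over composite moduli, and so gives nothing for prime $n$.

Here is the plan of the proof of Theorem \ref{thm:shapes}. A typical modulus can be written as $n=mpq$, with primes $p$ and $q$ in two well-separated ranges. Let $\gamma$ be a reduced basis of a root lattice of index $m$, viewed as a $2\times2$ matrix. In \S\ref{sec:mixing} we average over a short list of primes $p$. We find that the resulting shapes are well mixed unless $\gamma$ reduces mod $q$ into a very small subset of $\PGL_2(\F_q)$. We cannot determine the distribution of $\gamma$ mod $q$. However, an argument of Walsh \cite{walsh} shows that the matrices falling into these small sets for many $q$ all lie on a surface in $\PP^3$ of degree $x^{o(1)}$. In \S\ref{sec:surfaces} we use a third prime factor to show that such a surface contains few of our matrices. This is the step that fails when $d=2$.

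Theorems \ref{thm:level} and \ref{thm:quartic} are deduced in \S\ref{sec:divisors}.

\subsection*{Notation and conventions}
We reserve $p$, $q$, and $P$ for primes, and $L$ and $M$ for root lattices. Implied constants may depend on $F$, on the bounds in the definition of admissibility, and on anything declared fixed. Matrices carry the operator norm. For $\Lambda\in\X$, the \textsf{height} $\hgt(\Lambda)$ is the reciprocal of the length of a shortest nonzero vector. Curves and surfaces are taken over $\overline{\Q}$ and may be reducible.

Until \S\ref{sec:divisors}, $x$ is large and we write
\[ \LL=\log x,\qquad \I(a)=\big(\exp(\LL^{a}),\ \exp(\LL^{a+0.1})\big]. \]
Only $a=0.1$, $0.4$, and $0.6$ will occur.

\section{Preliminaries}
Let $\rho(n)$ be the number of root lattices of index $n$. If $(m,n)=1$, each root lattice of index $mn$ is uniquely an intersection $L\cap M$ with $n_L=m$ and $n_M=n$. Thus $\rho$ is multiplicative. We will often use that
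\begin{equation}\label{eq:divides} n_L\mid F(\mathbf v)\qquad\text{for every $\mathbf v\in L$}, \end{equation}
and that $F$ does not vanish on $\Z^2\setminus\{0\}$.

Since $F$ has nonzero discriminant, Hensel's lemma gives $\rho(p^e)\ll1$, and so $\rho(n)\le\tau(n)^{O(1)}$. For all but finitely many $p$, the number $\rho(p^e)=\rho(p)$ counts the degree one primes above $p$ in the number field defined by $F$. The ideal theorem and the prime ideal theorem therefore give constants $\kappa,c_0>0$ with
\begin{equation}\label{eq:landau}
\sum_{n\le z}\rho(n)=\kappa z+O(z^{1-c_0}),\qquad \sum_{p\le z}\rho(p)=\mathrm{Li}(z)+O\big(z e^{-c_0\sqrt{\log z}}\big).
\end{equation}
Suppose that $x^{1/2}\le y\le x$. The usual upper bound for sums of nonnegative multiplicative functions \cite[Theorem 01]{HT} yields
\begin{equation}\label{eq:sieve}
\sum_{\substack{n\le y\\ p\mid n\Rightarrow p\notin\I(a)}}\rho(n)\ll y\exp\Big(-\sum_{p\in\I(a)}\frac{\rho(p)}p\Big)\ll y\LL^{-0.1}.
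\end{equation}
Also, for each fixed $C$,
\begin{equation}\label{eq:squares}
\sum_{p>\exp(\LL^{0.1})}\ \sum_{\substack{n\le y\\ p^2\mid n}}\tau(n)^C\ll y\LL^{-1}.
\end{equation}

To control short vectors we use Hooley's function $\Delta(n)=\max_z\#\{m\mid n: z<m\le ez\}$, which satisfies $\Delta(mn)\le\tau(m)\Delta(n)$. For each fixed $\eta>0$ and all $V\ge1$,
\begin{equation}\label{eq:delta}
\sum_{0<|\mathbf v|\le V}\Delta(|F(\mathbf v)|)\ll V^2(\log 2V)^{\eta}.
\end{equation}
This comes from the work of de la Bret\`eche and Tenenbaum \cite{BT}, which carries over to binary forms the bound of Tenenbaum \cite{tenenbaum} for irreducible polynomials in one variable.

\begin{lem}\label{lem:short}
Fix $\eta>0$. For all $z>0$ and $V\ge 1$,
\begin{equation}\label{eq:short}
\sum_{z<n_L\le 2z}\#\{\mathbf v\in L:0<|\mathbf v|\le V\}\ll V^2(\log 2V)^\eta.
\end{equation}
For all $z,H\ge1$,
\begin{equation}\label{eq:height}
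\#\{L: n_L\le z,\ \hgt([L])>H\}\ll zH^{-2}(\log 2z)^{\eta}.
\end{equation}
\end{lem}

\begin{proof}
Write $\mathbf v=s\mathbf v_0$ with $\mathbf v_0$ primitive. By \eqref{eq:divides}, a lattice $L$ containing $\mathbf v$ has at most $\tau(s^d)\Delta(|F(\mathbf v_0)|)$ possible indices in $(z,2z]$. Given the index, $\mathbf v_0$ determines the components of $L$ at all primes not dividing $s$. This leaves $\tau(s)^{O(1)}$ choices for $L$. Summing over $|\mathbf v_0|\le V/s$ by \eqref{eq:delta}, and then over $s$, gives \eqref{eq:short}.

If $z'<n_L\le2z'$ and $\hgt([L])>H$, then $L$ has a nonzero vector shorter than $\sqrt{2z'}/H$. So \eqref{eq:height} follows by summing \eqref{eq:short} over dyadic $z'$.
\end{proof}

Next we recall the spectral gap for Hecke operators. Let $\Gamma(N)$ be the principal congruence subgroup, and give $\Y_N=\SL_2(\R)/\Gamma(N)$ its invariant probability measure. Suppose that $q\nmid N$, and put $\delta_0=\mathrm{diag}(1,q)$. Since $\Gamma(N)$ surjects onto $\SL_2(\F_q)$, each sublattice $K\subset\Z^2$ of index $q$ has the form $\delta_K\Z^2$ with $\delta_K\in\Gamma(N)\delta_0$. The operator attached to the double coset $\Gamma(N)\delta_0\Gamma(N)$ is
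\[ T_q\psi(h)=\frac1{q+1}\sum_K\psi(h\delta_K/\sqrt q). \]
The bounds toward the Ramanujan conjecture of Gelbart and Jacquet \cite{GJ} (see \cite{COU}) imply that, with an absolute implied constant,
\begin{equation}\label{eq:hecke}
\Big\|T_q\psi-\int\psi\Big\|_2\ll q^{-1/5}\|\psi\|_2\qquad(\psi\in L^2(\Y_N)).
\end{equation}

Finally, we need a form of Walsh's theorem \cite{walsh} that sets occupying few residue classes are algebraic. (For earlier work in the plane, see Helfgott and Venkatesh \cite{HV}.) Our hypotheses differ from his, so we give the proof, which follows his use of Siegel's lemma.

\begin{lem}\label{lem:walsh}
For each prime $q$ in a finite set of primes exceeding $Q\ge2$, let $E_q\subset\PP^3(\F_q)$, and put $S=\sum_q\#E_q$. Let $\mathcal G$ be a set of primitive vectors in $\Z^4\cap[-B,B]^4$, each of which reduces into $E_q$ for at least $W>0$ of the primes $q$. If $D$ is a positive integer with
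\[ D^3\ge 24S/W\qquad\text{and}\qquad (D+1)^6B^{2D}<Q^{W/2}, \]
then some nonzero form of degree $D$ vanishes on $\mathcal G$.
\end{lem}

\begin{proof}
Say that $\gamma\in\mathcal G$ \textsf{covers} the pair $(q,\xi)$, where $\xi\in E_q$, if $\gamma$ reduces to $\xi$ mod $q$. Choose $\gamma_1,\gamma_2,\ldots\in\mathcal G$, each covering at least $W/2$ pairs not covered before, for as long as possible. The process stops after $R\le 2S/W$ steps. Every $\gamma\in\mathcal G$ then has more than $W/2$ primes $q$ at which it agrees in $\PP^3(\F_q)$ with some $\gamma_i$.

There are $J=\binom{D+3}{3}$ monomials of degree $D$, and $2R\le J\le(D+1)^3$. By Siegel's lemma, some nonzero form $G$ of degree $D$, with integer coefficients bounded by $JB^D$, vanishes at $\gamma_1,\dots,\gamma_R$. For $\gamma\in\mathcal G$, the integer $G(\gamma)$ is divisible by more than $W/2$ primes exceeding $Q$. Since $|G(\gamma)|\le J^2B^{2D}<Q^{W/2}$, it is zero.
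\end{proof}

\section{Root lattices avoid surfaces of small degree}\label{sec:surfaces}
In this section and the next, $x^{1/2}\le y\le x$. We call a root lattice $L$ \textsf{tame} if $n_L\le y$ and $\hgt([L])\le\LL$. By \eqref{eq:height}, for every $z\le y$,
\begin{equation}\label{eq:wild}
\#\{L: n_L\le z,\ L\text{ is not tame}\}\ll z/\LL.
\end{equation}
For each tame $L$, fix a positively oriented reduced basis, and let $\gamma_L$ be the matrix with these columns. Then
\[ L=\gamma_L\Z^2,\qquad\det\gamma_L=n_L,\qquad\|\gamma_L\|\ll\LL\sqrt{n_L}. \]
Since $\Z^2/L$ is cyclic, the entries of $\gamma_L$ have no common factor. Distinct tame lattices therefore give distinct points $\gamma_L\in\PP^3(\Q)$, which we call the \textsf{tame points}.

\begin{prop}\label{prop:surface}
A surface in $\PP^3$ of degree at most $\exp(2\LL^{0.5})$ contains $O(y\LL^{-0.1})$ tame points.
\end{prop}

We work upward in dimension, starting with lines.

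\begin{lem}\label{lem:line}
The determinants of the tame points on any given line all divide a single positive integer of size $x^{O(1)}$.
\end{lem}

\begin{proof}
We may assume that the line contains two tame points $\gamma$ and $\gamma'$. The integer matrices in their span form a lattice of rank $2$, which has a basis $A_1,A_2$ with entries of size $x^{O(1)}$. As $\gamma^{-1}\gamma'$ is not scalar, one of $(1,0)$, $(0,1)$, $(1,1)$ fails to be an eigenvector for it. Call this vector $\mathbf e$. Then $A_1\mathbf e$ and $A_2\mathbf e$ are linearly independent.

It follows that $G_1(s,t)=F(sA_1\mathbf e+tA_2\mathbf e)$ is irreducible of degree $d\ge3$. On the other hand, $G_2(s,t)=\det(sA_1+tA_2)$ is a nonzero quadratic form. So the resultant of $G_1$ and $G_2$ is a nonzero integer, of size $x^{O(1)}$.

A tame point on the line has the form $\gamma_L=sA_1+tA_2$ with $(s,t)=1$. We have $n_L=G_2(s,t)$, and $n_L\mid G_1(s,t)$ by \eqref{eq:divides}. Hence $n_L$ divides the resultant.
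\end{proof}

Call a plane \textsf{special} if it has the form $\{\gamma:\gamma\mathbf v\wedge\mathbf w=0\}$ for nonzero $\mathbf v,\mathbf w\in\overline\Q^2$, where $\wedge$ denotes the determinant of two vectors. These planes are the closures of the cosets of Borel subgroups of $\PGL_2$.

\begin{lem}\label{lem:curve}
A curve of degree $e$ contains at most $ey^{3/4+o(1)}$ tame points. A special plane contains at most $y^{3/4+o(1)}$ tame points.
\end{lem}

\begin{proof}
By the divisor bound, only $y^{o(1)}$ root lattices have index dividing a given nonzero integer of size $x^{O(1)}$. In particular, Lemma \ref{lem:line} shows that a line contains $y^{o(1)}$ tame points.

Let $B\ll\LL\sqrt y$ bound the entries of the tame points, and consider an irreducible curve of degree $e\ge2$. Three of the four coordinates are linearly independent on it. By Siegel's lemma, each tame point satisfies a nontrivial linear equation in these three coordinates with integer coefficients $O(B^{1/2})$. There are $O(B^{3/2})$ such equations, and each has at most $e$ solutions on the curve. This proves the first claim.

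Now take a special plane. We may assume that it contains three noncollinear tame points. Its equation is then rational, of height $x^{O(1)}$, so we can take $\mathbf v$ and $\mathbf w$ to be primitive integer vectors of size $x^{O(1)}$. If $\gamma_L$ lies on the plane, then $\gamma_L\mathbf v=a\mathbf w$ for a nonzero integer $a$. Applying the adjugate of $\gamma_L$ shows that $a$ divides $n_L\mathbf v$. Thus $n_L=ab$ for an integer $b$.

By \eqref{eq:divides}, $n_L\mid F(a\mathbf w)$. So each $a$ arises from $y^{o(1)}$ lattices, and this disposes of the cases $|a|\le y^{3/4}$. In the remaining cases, $|b|\le y^{1/4}$. The first column $\mathbf c$ of $\gamma_L$ satisfies $\mathbf c\wedge\mathbf w=b\,((1,0)\wedge\mathbf v)$, which leaves $O(B)$ choices of $\mathbf c$ for each $b$. Since $n_L\mid F(\mathbf c)$, each $\mathbf c$ arises from $y^{o(1)}$ lattices.
\end{proof}

A general surface can contain far more than $y$ integer points of the relevant size, so direct counting no longer suffices. Instead we intersect the surface with its translates, as in the escape from subvarieties of Eskin, Mozes, and Oh \cite{EMO}.

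\begin{proof}[Proof of Proposition \ref{prop:surface}]
Put $D_0=\exp(2\LL^{0.5})$. By Lemma \ref{lem:curve}, we may discard the irreducible components of the surface that are special planes. Let $V_1,\dots,V_r$ be the others, so that $r\le D_0$.

Let $L'$ be a tame lattice with $\gamma_{L'}$ on some $V_j$. By \eqref{eq:sieve} and \eqref{eq:squares}, we may assume that
\begin{enumerate}
\item[(i)] there is a prime $P\in\I(0.6)$ with $P\parallel n_{L'}$.
\end{enumerate}
Choose such a $P$, and write $L'=L\cap M$ with $n_M=P$ and $n_L=n_{L'}/P$. We call $L$ the \textsf{parent} of $L'$, and $L'$ a \textsf{child} of $L$. We may also assume that
\begin{enumerate}
\item[(ii)] $L$ is tame,
\end{enumerate}
since by \eqref{eq:wild} the exceptions number $\ll\sum_P y/(P\LL)\ll y(\log\LL)/\LL$.

Now $\gamma_{L'}=\gamma_L\delta$, where $\delta$ is an integer matrix with $\|\delta\|\ll\LL^2\sqrt P$. Thus $\delta$ belongs to the set $\mathcal D$ of nonsingular integer matrices with entries bounded by $\exp(\LL^{0.7})$. We may further suppose that
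\begin{enumerate}
\item[(iii)] whenever $\gamma_L\in V_j\delta^{-1}\cap V_j\delta'^{-1}$ with $\delta,\delta'\in\mathcal D$ and $1\le j\le r$, the surfaces $V_j\delta^{-1}$ and $V_j\delta'^{-1}$ coincide.
\end{enumerate}
Indeed, if (iii) fails then B\'ezout's theorem places $\gamma_L$ on a fixed curve of degree at most $(\#\mathcal D)^2D_0^2=y^{o(1)}$. By Lemma \ref{lem:curve} there are at most $y^{3/4+o(1)}$ such parents, and each has $y^{o(1)}$ children.

Fix $j$ and a parent $L$ satisfying (ii) and (iii). We claim that $L$ has $O(\LL)$ children on $V_j$. Suppose that $\gamma_L\delta$ is one of them, and let
\[ H=\{h\in\PGL_2: V_jh=V_j\}. \]
This is an algebraic group. If $\gamma_L\delta'$ is any child on $V_j$, then (iii) shows that $\delta^{-1}\delta'$ is a rational point of $H$.

Since $\gamma_L\delta H\subset V_j$, we have $\dim H\le2$. If equality held, $H$ would be a Borel subgroup and $V_j$ a special plane. So $\dim H\le 1$, and we check that the rational points of $H$ lie on $O(1)$ lines. When $H$ is finite, they form a finite subgroup of $\PGL_2(\Q)$, which has order at most $12$. When $\dim H=1$, the identity component is a torus or a unipotent group, and each component of $H$ lies on a line. In the torus case there are at most two components. In the unipotent case, the components are distinguished by the eigenvalue ratio $\zeta$, which is a root of unity. At a rational point, $\zeta+\zeta^{-1}$ is rational, and this leaves $O(1)$ values of $\zeta$.

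The children of $L$ on $V_j$ therefore lie on $O(1)$ lines. By Lemma \ref{lem:line}, they involve only $O(\LL)$ primes $P$. As $\rho(P)\le d$, the claim follows.

Every parent has index at most $y\exp(-\LL^{0.6})$. Hence the number of $L'$ satisfying (i)--(iii) is $O(y\exp(-\LL^{0.6})D_0\LL)$, which is negligible.
\end{proof}

\section{Mixing by prime factors: Proof of Theorem \ref{thm:shapes}}\label{sec:mixing}
We may assume that $\int f\,d\mu_\X=0$ and $\|f\|\le1$. Set
\[ \eps=\LL^{-0.04},\qquad k=\lfloor\LL^{0.1}\rfloor,\qquad\beta=\exp(-\LL^{0.01}). \]
Divide $\I(0.1)$ into intervals $(R,R']$ and $\I(0.4)$ into intervals $(Q,Q']$, with all ratios $R'/R$ and $Q'/Q$ lying in $[1+\eps,1+3\eps]$. Given one interval of each kind, let $\A$ and $\A'$ be the sets of root lattices of prime index in $(R,R']$ and $(Q,Q']$, respectively. By \eqref{eq:landau},
\begin{equation}\label{eq:sizes}
\#\A\asymp\eps R/\log R,\qquad\#\A'\asymp\eps Q/\log Q.
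\end{equation}

\begin{prop}\label{prop:box}
Uniformly in the choice of intervals,
\[ \sum_{n_L\le y}\bigg|\frac1{\#\A\,\#\A'}\sum_{M\in\A}\sum_{M'\in\A'}f([L\cap M\cap M'])\bigg|\ll\eps y. \]
\end{prop}

Let us first see that this implies Theorem \ref{thm:shapes}. We extract the two primes by Ramar\'e's identity, as in \cite{MR}. Let $\omega_1(n)$ and $\omega_2(n)$ count the distinct prime factors of $n$ in $\I(0.1)$ and $\I(0.4)$, and consider
\begin{equation}\label{eq:ramare}
\sum_{\substack{p\in\I(0.1)\\ q\in\I(0.4)}}\ \sum_{\substack{n_M=p\\ n_{M'}=q}}\ \sum_{n_L\le x/pq}\frac{w(L)\,f([L\cap M\cap M'])}{(1+\omega_1(n_L))(1+\omega_2(n_L))}.
\end{equation}
Suppose that $n\le x$ has $\omega_1(n)\omega_2(n)>0$ and has no repeated prime factor exceeding $\exp(\LL^{0.1})$. Then each root lattice $L'$ of index $n$ occurs in \eqref{eq:ramare} with total weight $w(L')$. By \eqref{eq:sieve} and \eqref{eq:squares}, the sum in Theorem \ref{thm:shapes} thus differs from \eqref{eq:ramare} by $O(x\LL^{-0.1})$.

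For $p\in(R,R']$ and $q\in(Q,Q']$, replace the condition $n_L\le x/pq$ by $n_L\le x/RQ$. By \eqref{eq:landau}, the total error is $\ll\eps x\sum_{p,q}1/pq\ll\eps x(\log\LL)^2$. Proposition \ref{prop:box}, with $y=x/RQ$, gives the same bound for the resulting sum. Since $\eps(\log\LL)^2\ll\LL^{-1/30}$, the theorem follows.

It remains to prove Proposition \ref{prop:box}. The next lemma supplies the small exceptional sets required by Lemma \ref{lem:walsh}.

\begin{lem}\label{lem:mix}
Let $p_1,\dots,p_k\in\I(0.1)$ be distinct primes, and let $K_i\subset\Z^2$ be any sublattice of index $p_i$. Let $q\in\I(0.4)$, and let $g\in\SL_2(\R)$ satisfy $\|g\|\ll\LL$. Then
\begin{equation}\label{eq:good}
\bigg|\frac1k\sum_{i=1}^k f\big(g[K\cap K_i]\big)\bigg|\le\eps
\end{equation}
for all but at most $\beta q$ of the sublattices $K\subset\Z^2$ of index $q$.
\end{lem}

\begin{proof}
Put $N=p_1\cdots p_k$, so that $N\le\exp(\LL^{0.3})$. Let $K_i'=\{\mathbf v\in\Z^2:\delta_0\mathbf v\in K_i\}$, a sublattice of index $p_i$. Since $\delta_K\equiv\delta_0\pmod N$, we have $K\cap K_i=\delta_KK_i'$. The average in \eqref{eq:good} is therefore $\Theta(g\delta_K/\sqrt q)$, where
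\[ \Theta(h)=\frac1k\sum_{i=1}^kf(h[K_i']). \]
As $\Gamma(N)$ preserves each $K_i'$, this is a function on $\Y_N$.

We first bound the measure of $E=\{h\in\Y_N:|\Theta(h)|>\eps/2\}$. Fix $h$, and choose $\sigma$ uniformly from $\SL_2(\Z)/\Gamma(N)\cong\prod_i\SL_2(\F_{p_i})$. The lattices $\sigma K_i'$ are independent, and each is uniform among the sublattices of its index. So $\Theta(h\sigma)$ is the average of $k$ independent variables in $[-1,1]$, with means $T_{p_i}f(h\Z^2)$. We apply Hoeffding's inequality to these variables. To the average of their means we apply Chebyshev's inequality and the level $1$ case of \eqref{eq:hecke}. This gives
\[ \mathrm{meas}(E)\ll\exp(-k\eps^2/32)+\eps^{-2}\exp(-\tfrac25\LL^{0.1})\ll\beta^2. \]

Now let $\lambda$ be the proportion of $K$ for which \eqref{eq:good} fails, and let $U\subset\Y_N$ be the image of $\{ug:u\in\SL_2(\R),\ \|u-I\|\le\eps/2\}$. Since $|\Theta(uh)-\Theta(h)|\le\|u-I\|$, we have $T_q1_E\ge\lambda$ throughout $U$. The map $u\mapsto ug\Gamma(N)$ is injective on a ball about $I$ of radius $\gg\|g\|^{-2}$, and $\Gamma(N)$ has index at most $N^3$. Hence $\mathrm{meas}(U)\gg\LL^{-6}N^{-3}\gg N^{-4}$. By \eqref{eq:hecke},
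\[ \lambda\le\mathrm{meas}(E)+O\big(q^{-1/5}\,\mathrm{meas}(U)^{-1/2}\big)\ll\beta^2+q^{-1/5}N^2\ll\beta^2. \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:box}]
An average over $M\in\A$ is the expected value of the average over $k$ independent uniform samples $M_1,\dots,M_k$ from $\A$. The indices of these samples are distinct with probability $1-O(k^2/\#\A)=1-O(\eps)$. So we may fix $M_1,\dots,M_k$ with distinct prime indices $p_1,\dots,p_k$. It is then enough to show that
\begin{equation}\label{eq:goal}
\frac1{\#\A'}\sum_{M'\in\A'}\bigg|\frac1k\sum_{i=1}^kf([L\cap M_i\cap M'])\bigg|\ll\eps
\end{equation}
for all but $O(\eps y)$ of the $L$ with $n_L\le y$.

By \eqref{eq:wild}, we may assume that $L$ is tame. We may also assume that no $p_i$ divides $n_L$, which excludes $O(ky/R)$ lattices. Then $K_i=\{\mathbf v\in\Z^2:\gamma_L\mathbf v\in M_i\}$ has index $p_i$. Choose a set of $\LL^{O(1)}$ matrices $g\in\SL_2(\R)$, each of norm $O(\LL)$, such that every tame $L$ has
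\[ \gamma_L/\sqrt{n_L}=ug,\qquad\|u-I\|\le\eps, \]
for some $g$ in the set. Select one such $g$ for each $L$, and call $(g,K_1,\dots,K_k)$ the \textsf{type} of $L$. There are at most $\exp(2\LL^{0.3})$ types.

Fix a type. Identify sublattices of index $q$ with points of $\PP^1(\F_q)$. For each prime $q$ occurring as an index in $\A'$, let $E_q\subset\PGL_2(\F_q)\subset\PP^3(\F_q)$ consist of the elements that send some $K$ violating \eqref{eq:good} to a zero of $F$. By Lemma \ref{lem:mix},
\[ \#E_q\ll\beta q^3. \]

Let $L$ have the given type, and let $M'\in\A'$ have index $q\nmid n_L$. Put $K=\{\mathbf v\in\Z^2:\gamma_L\mathbf v\in M'\}$. Then
\[ [L\cap M_i\cap M']=ug[K\cap K_i]. \]
So the absolute value in \eqref{eq:goal} is at most $2\eps$ unless $\gamma_L$ reduces into $E_q$. Only $O(\LL)$ primes divide $n_L$, and each $q$ is the index of at most $d$ lattices $M'$. Thus \eqref{eq:goal} holds unless $\gamma_L$ reduces into $E_q$ for at least $W=\eps\#\A'$ primes $q$.

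We apply Lemma \ref{lem:walsh} to these remaining matrices $\gamma_L$, with $B=x$ and $D=\lfloor Q/\LL^3\rfloor$. The first hypothesis on $D$ holds because $S/W\ll\beta Q^3/\eps$. The second holds because
\[ \log\big((D+1)^6B^{2D}\big)\ll Q/\LL^2,\qquad\text{while}\qquad W\log Q\gg\eps^2Q \]
by \eqref{eq:sizes}. So the remaining matrices of each type lie on a surface of degree at most $Q$. The union of these surfaces over all types has degree at most $Q\exp(2\LL^{0.3})\le\exp(2\LL^{0.5})$. By Proposition \ref{prop:surface}, it contains $O(y\LL^{-0.1})=O(\eps y)$ tame points. This proves Proposition \ref{prop:box}, and with it Theorem \ref{thm:shapes}.
\end{proof}

\section{Divisors of $F(u,v)$}\label{sec:divisors}
From now on $X$ is large and $\LL=\log X$. Root lattices detect the condition $n\mid F(\mathbf v)$ directly only for primitive $\mathbf v$. The following identity accounts for common factors.

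\begin{lem}\label{lem:identity}
There are integers $b(t,j,L)$ such that, for all $n\ge 1$ and all nonzero $\mathbf v\in\Z^2$,
\begin{equation}\label{eq:identity}
1_{n\mid F(\mathbf v)}=\sum_{t\ge1}\ \sum_{j\mid(n,t^d)}\ \sum_{n_L=n/j}b(t,j,L)\,1_{\mathbf v\in tL}.
\end{equation}
They satisfy $|b(t,j,L)|\le\tau(t)^{O(1)}$ and depend on $L$ only through its components at the primes dividing $t$. Moreover, replacing $1_{\mathbf v\in tL}$ by $1/(t^2n_L)$ on the right of \eqref{eq:identity} gives $\alpha(n)$.
\end{lem}

\begin{proof}
Write $\mathbf v=s\mathbf v_0$ with $\mathbf v_0$ primitive, and put $n'=n/(n,s^d)$. Then $n\mid F(\mathbf v)$ precisely when $\mathbf v_0$ lies in a root lattice of index $n'$, and this lattice is unique. Detecting primitivity with the M\"obius function gives
\[ 1_{n\mid F(\mathbf v)}=\sum_{s,e\ge1}\mu(e)\sum_{n_{L'}=n/(n,s^d)}1_{\mathbf v\in s(L'\cap e\Z^2)}. \]
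Here $L'\cap e\Z^2=eL$, where $L$ is the root lattice of index $n'/(n',e)$ containing $L'$. Group the terms according to $L$, $t=se$, and $j=(n,s^d)(n',e)$. Note that $j\mid t^d$. Given $s$, $e$, $j$, and $L$, the lattice $L'$ is determined away from the primes dividing $t$. The number of choices for it is at most $\tau(t)^{O(1)}$ and depends on $L$ only at those primes. This proves \eqref{eq:identity}.

For the last assertion, average \eqref{eq:identity} over the nonzero $\mathbf v\in[-V,V]^2$ and let $V\to\infty$. Dominated convergence applies, since $O(V^2/t^2)$ of these vectors lie in $t\Z^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:level}}
Let $a>0$ be a small constant depending only on $d$, and suppose that $y\le X^2\LL^a$. We split the sum into ranges $Y<n\le2Y$, writing $\mathcal E(Y)$ for the contribution of one range. By Lemma \ref{lem:identity},
\[ \mathcal E(Y)=\sum_{t\ge1}\sum_{j\mid t^d}\mathcal E_{t,j}, \]
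where, with $z=Y/j$,
\[ \mathcal E_{t,j}=\sum_{z<n_L\le2z}b(t,j,L)\left(\#\big(tL\cap\B\setminus\{0\}\big)-\frac{\area(\B)}{t^2n_L}\right). \]
Estimating the two terms separately by \eqref{eq:short} and \eqref{eq:landau} gives $\mathcal E_{t,j}\ll\tau(t)^{O(1)}(X/t)^2\LL^{o(1)}$. Hence, for every $T\ge1$,
\begin{equation}\label{eq:truncate}
\mathcal E(Y)=\sum_{t\le T}\sum_{j\mid t^d}\mathcal E_{t,j}+O\big(X^2T^{-1/2}\LL^{o(1)}\big).
\end{equation}

Suppose first that $Y\le X^2\LL^{-a}$. Here we argue as Greaves and Daniel do. Davenport's lemma \cite{davenport}, applied in a reduced basis, shows that the difference in parentheses is $O\big(1+X\hgt([L])/(t\sqrt{n_L})\big)$. By \eqref{eq:height},
\[ \mathcal E_{t,j}\ll\tau(t)^{O(1)}\big(Y+X\sqrt Y\LL^{o(1)}/t\big). \]
Taking $T=X/\sqrt Y$ in \eqref{eq:truncate}, we find that $\mathcal E(Y)\ll X^2(Y/X^2)^{1/4}\LL^{o(1)}$. These ranges contribute $O(X^2\LL^{-a/4+o(1)})$ in total.

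There remain $O(\log\LL)$ ranges with $X^2\LL^{-a}<Y\le X^2\LL^a$. For these we take $T=\LL^a$. Fix $t\le T$ and $j\mid t^d$, and put $\theta=\LL^{-1/120}$. The sets $\B/(t\sqrt m)$, for $z\le m\le 2z$, all lie in a disc about the origin of radius $r$, where $1\le r\le\LL^{O(a)}$. The quantity to be estimated is the number of nonzero points of $[L]$ in $\B/(t\sqrt{n_L})$.

Divide $(z,2z]$ into $O(1/\theta)$ intervals whose endpoints have ratio at most $1+\theta$. Since $\B$ is admissible, the points within $O(\theta r)$ of the boundary of $\B/(t\sqrt m)$ form a set of area $O(\theta r^2)$. So for each interval there are functions $\psi^\pm\colon\R^2\to[0,1]$, supported within $O(r)$ of the origin and with Lipschitz constant $O(1/\theta)$, such that
\[ \psi^-\le1_{\B/(t\sqrt m)}\le\psi^+\qquad\text{and}\qquad\int\psi^\pm=\frac{\area(\B)}{t^2m}+O(\theta r^2) \]
for all $m$ in the interval. Let $\chi(\Lambda)$ equal $1$ when $\hgt(\Lambda)\le1/\theta$, equal $0$ when $\hgt(\Lambda)\ge2/\theta$, and be linear in $\log\hgt(\Lambda)$ in between. Set
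\[ f^\pm(\Lambda)=\chi(\Lambda)\sum_{\mathbf v\in\Lambda\setminus\{0\}}\psi^\pm(\mathbf v). \]

A lattice $\Lambda\in\X$ has $O(r^2\hgt(\Lambda))$ points within $O(r)$ of the origin. We use this in three ways. First, it gives $\|f^\pm\|\ll r^2\theta^{-2}$. Second, since $\mu_\X\{\hgt>H\}\ll H^{-2}$, Siegel's mean value theorem gives
\[ \int_\X f^\pm\,d\mu_\X=\int\psi^\pm+O(\theta r^2). \]
Third, by \eqref{eq:height}, the root lattices with $n_L\le2z$ and $\hgt([L])>1/\theta$ account for a total of $O(z\theta r^2\LL^{o(1)})$ points.

We now apply Theorem \ref{thm:shapes} to $f^\pm$ at both ends of each interval. As weights we use the positive and negative parts of $b(t,j,L)$, suitably scaled. This is permitted because $\log z\asymp\LL$ and $t\le\log z$. Summing over the intervals,
\[ \mathcal E_{t,j}\ll z\LL^{O(a)}\big(\theta+\theta^{-3}\LL^{-1/30}\big)\ll X^2\LL^{O(a)-1/120}. \]
By \eqref{eq:truncate},
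\[ \mathcal E(Y)\ll X^2\big(\LL^{O(a)-1/120}+\LL^{-a/2+o(1)}\big). \]
The constants in the exponents $O(a)$ depend only on $d$. Choosing $a$ small enough, we obtain Theorem \ref{thm:level} with $c=a/5$.

\subsection{Proof of Theorem \ref{thm:quartic}}
We have $\alpha(p)=\rho(p)/p+O(p^{-2})$. Sorting vectors by the power of $p$ dividing them shows that $\alpha(p^e)\ll p^{-\max\{2,e/2\}}$ for $e\ge2$. Thus $\sum_n n\alpha(n)n^{-s}$ is the Dedekind zeta function of the field defined by $F$, multiplied by a Dirichlet series that converges absolutely for $\Re s>3/4$. By the ideal theorem and partial summation, there are constants $A$, $A'$, and $c_1>0$ with
\begin{equation}\label{eq:alphasum}
\sum_{n\le Y}\alpha(n)=A\log Y+A'+O(Y^{-c_1}).
\end{equation}

Let $c<1$ be as in Theorem \ref{thm:level}. Consider first the part of $X\B_0$ on which $|F|\le X^4\LL^{-8}$. There some linear factor of $F$ is $O(X\LL^{-2})$, so this part has area $O(X^2\LL^{-2})$. At each of its nonzero integer points, $\tau(|F(\mathbf v)|)$ is at most twice the number of divisors not exceeding $X^2$. By Theorem \ref{thm:level} and \eqref{eq:alphasum}, these points contribute $O(X^2\LL^{-c})$. The integral of $A\log|F|+2A'$ over this part is also $O(X^2\LL^{-c})$. To see this, write $\log|F(\mathbf v)|=4\log X+\log|F(\mathbf v/X)|$ and apply Cauchy--Schwarz to the second term.

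Now put $\theta=\LL^{-c/2}$. Divide the rest of $X\B_0$ into $O(\theta^{-1}\log\LL)$ admissible sets
\[ \B_Y=\{\mathbf v\in X\B_0: Y^2<|F(\mathbf v)|\le(1+\theta)^2Y^2\},\qquad X^2\LL^{-4}\le Y\ll X^2. \]
At an integer point of $\B_Y$, pairing complementary divisors gives
\[ 2\#\{n\le Y:n\mid F(\mathbf v)\}\le\tau(|F(\mathbf v)|)\le2\#\{n\le(1+\theta)Y:n\mid F(\mathbf v)\}. \]
We sum over $\mathbf v$ and apply Theorem \ref{thm:level} and \eqref{eq:alphasum} to both sides. This yields
\[ \sum_{\mathbf v\in\B_Y\cap\Z^2}\tau(|F(\mathbf v)|)=\int_{\B_Y}\big(A\log|F|+2A'\big)+O\big(\theta\area(\B_Y)+X^2\LL^{-c}\big). \]
Adding the contributions of all the pieces, the sum in Theorem \ref{thm:quartic} equals
\[ \int_{X\B_0}\big(A\log|F|+2A'\big)+O\big(X^2\LL^{-c/2}\log\LL\big). \]
The theorem follows, with $c'=c/3$ and
\begin{equation}\label{eq:constants}
C_1=4A\area(\B_0),\qquad C_2=\int_{\B_0}\big(A\log|F|+2A'\big).
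\end{equation}

\end{document}
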